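\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\de}{\mathop{}\!\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{A full large deviation principle for the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}

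\begin{document}

\begin{abstract}
We consider the interchange process in a box of side $N$ in $\bb Z^d$, on all
time scales longer than $N$ and at most of order $N^2$. We prove a large
deviation principle, with matching bounds, for the empirical measure of the
particle trajectories. In one dimension and below the diffusive scale, the rate
of every permuton process is its Dirichlet energy; the lower bound was known
only for regular solutions of the incompressible Euler equations. In higher
dimension the rate is infinite unless the mean velocity vanishes. As an
application, we find the exponential asymptotics of the number of ways to write
a given permutation as a product of $M$ adjacent transpositions, for
$N^2\ll M\ll N^3/\log N$.
\end{abstract}

\maketitle

\section{Introduction}

The interchange process is a basic model of mixing by local moves.
Distinguishable particles fill the sites of a graph, and the two particles at the
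ends of an edge trade places whenever the Poisson clock of that edge rings. On
$\{1,\dots,N\}$ this is the random walk on the symmetric group generated by
adjacent transpositions. If the clocks ring at a rate of order
$\theta_N\ll N^2$, no macroscopic motion is typically seen in a time of order
one. A macroscopic rearrangement is a rare event, described in the limit by a law
$P$ on paths in $[0,1]$ whose one-time marginals are all uniform. Such laws are
the generalized incompressible flows of Brenier \cite{Br}, also called permuton
processes. The natural candidate for their cost is the Dirichlet energy
\begin{equation}\label{energy}
 \frac12\,E_P\int_0^T|\dot X_t|^2\de t .
\end{equation}

The energy \eqref{energy} entered the study of permutations through random
sorting networks \cite{AHRV,RVV,Da}. Kotowski and Vir\'ag \cite{KV} gave it a
large deviation meaning. For $\theta_N=N^\alpha$, $\alpha\in(1,2)$, they proved the
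upper bound at speed $N^{3-\alpha}$ with rate \eqref{energy}. They proved the
lower bound at those $P$ which solve the incompressible Euler equations in
Brenier's sense and satisfy some regularity assumptions. From this they deduced
the asymptotic number of relaxed sorting networks, that is, of long words in
adjacent transpositions whose product is close to the reverse permutation. To
our knowledge, the lower bound for a general permuton process has remained open.
At the diffusive scale $\theta_N=N^2$, the large deviations of the densities of
finitely many species of stirred particles are studied in \cite{CRW}, and those of
the trajectories of the symmetric exclusion process in \cite{QRV}.

Lower bounds restricted to regular paths are common in the theory of particle
systems, and the restriction may or may not be removable. It can be removed for
the zero-range process, see \cite{FGH} and the references there, while for Kac's
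model the predicted rate function is wrong outside the regular class \cite{He}.

We follow the approach developed by Basile, Benedetto, Bertini and Orrieri
\cite{BBBO} for Kac-like walks. There the empirical measure is paired with the
empirical flow. The pair obeys a linear balance equation, and the essential part
of its cost is jointly convex. Since the conservation law is linear too, a rough
pair can be regularized by convolution. A regular pair is then produced by
perturbed rates, obtained by dividing the flow by the density. To bring the
interchange process into this form, we colour each particle by a coarse record of
its past. The densities $\rho_a$ and the flows $w_a$ of the colours satisfy
\begin{equation}\label{bal}
 \partial_t\rho_a+\nabla\cdot w_a=\frac\kappa2\Delta\rho_a,\qquad
 \sum_a\rho_a=1,\qquad \sum_a w_a=0,
\end{equation}
where $\kappa=\lim\theta_N/N^2$, and their cost is
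\begin{equation}\label{J}
 \mc J(\rho,w)=\frac12\sum_a\iint\frac{|w_a|^2}{\rho_a}\de x\de t .
\end{equation}
All the constraints in \eqref{bal}, incompressibility included, are linear, and
$\mc J$ is convex. No equation of motion for the particles is needed.

Formula \eqref{J} can be read off from the clocks. Changing the rate of a Poisson
clock from $\theta_N/2$ to $(\theta_N+Ng)/2$ costs about $N^2g^2/(4\theta_N)$ per
unit time, provided $\theta_N\gg N$. To give velocity $G_a=w_a/\rho_a$ to colour
$a$, one takes $g=G_a-G_{a'}$ on the edges with colours $a,a'$. Averaging over
independent colours yields \eqref{J}.

Here we prove the full large deviation principle in every dimension, whenever
$\theta_N/N\to\infty$ and $\theta_N/N^2$ has a finite limit. In dimension one it
removes the restriction in \cite{KV}. In dimension $d\ge2$ the energy alone is
not the right answer: an exchange carries no net mass, and this survives in the
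limit as the last condition in \eqref{bal}. We then show that the final
permutation can be prescribed exactly, and not only approximately. This gives the
short-time asymptotics of the heat kernel of the symmetric group and a formula for
the number of long words with a given product.

Several tools come from elsewhere. Colouring by the past is used in \cite{QRV},
and perturbations depending on a difference of velocities in \cite{KV}. The
superexponential estimate is in the style of \cite{KOV}, and the law of large
numbers for the perturbed process is proved by Yau's relative entropy method
\cite{Ya}. The sources of the other auxiliary estimates are given where they
are used.

\section{Notation and main results}

\subsection*{Interchange process}
Let $\Omega=[0,1]^d$, and let $\Omega_N$ be the set of the centres of the $N^d$
cubes of side $1/N$ that tile $\Omega$. An \emph{edge} is a pair $e=(x,y)$ of points
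of $\Omega_N$ such that $y-x$ is $1/N$ times a coordinate vector. We write $i(e)$
for the index of that vector and $\bar e$ for the midpoint of $e$. Initially each
site $z\in\Omega_N$ carries one particle, whose position at time $t$ is denoted by
$X^z_t$. Each edge exchanges its two particles at rate $\theta_N/2$. We fix $T>0$
and write $\bb P^N$, $\bb E^N$ for probability and expectation. Set
\begin{equation*}
 \kappa_N:=\frac{\theta_N}{N^2},\qquad s_N:=\frac{N^d}{\kappa_N}=\frac{N^{d+2}}{\theta_N}.
\end{equation*}

\begin{assumption}\label{ass}
As $N\to\infty$, $\theta_N/N\to\infty$ and $\kappa_N\to\kappa\in[0,\infty)$.
\end{assumption}

This is in force throughout. It implies $N^d\le Cs_N$.

\subsection*{Empirical measure}
Let $\ms D=D([0,T];\Omega)$, with a complete Skorokhod metric bounded above by the
uniform distance. Let $\ms P(\ms D)$ be the space of probabilities on $\ms D$, with
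the Prokhorov distance $\dist$. The \emph{empirical measure} of the trajectories is
\begin{equation*}
 \mu^N:=\frac1{N^d}\sum_{z\in\Omega_N}\delta_{X^z}\in\ms P(\ms D).
\end{equation*}
We denote by $\ms S$ the closed set of \emph{incompressible} laws: those
$P\in\ms P(\ms D)$ that are carried by continuous paths and under which $X_t$ is
uniform on $\Omega$ for every $t$.

\subsection*{The rate function}
A function on $\Omega$ is \emph{regular} if it is the restriction of a smooth
function on $\bb R^d$ that is even and $2$-periodic in each coordinate. A vector
field is regular if its $i$-th component is the restriction of a smooth
$2$-periodic function that is odd in $x_i$ and even in the other coordinates. Its
normal component then vanishes on $\partial\Omega$. Regular functions and fields
that depend on time are required to be jointly smooth.

\begin{definition}\label{def:drift}
A \emph{drift} of $P\in\ms S$ is an $\bb R^d$-valued process
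$b\in L^2(\de t\otimes P)$, predictable for the canonical filtration, such that for
every regular $\phi$
\begin{equation}\label{mp}
 \phi(X_t)-\int_0^t\Big\{\frac\kappa2\Delta\phi(X_s)+b_s\cdot\nabla\phi(X_s)\Big\}\de s
\end{equation}
is a $P$-martingale. The drift is \emph{centred} if $E_P[b_t|X_t]=0$ for a.e.\ $t$.
\end{definition}

A drift is unique. Indeed, a continuous martingale of finite variation is
constant, and we may take $\phi=\cos\pi x_i$, whose derivative vanishes only on
$\partial\Omega$. We define
\begin{equation}\label{I}
 I(P):=\begin{cases}\displaystyle\frac12E_P\int_0^T|b_t|^2\de t
 &\text{if $P\in\ms S$ has a centred drift $b$,}\\[2mm]
 +\infty&\text{otherwise.}\end{cases}
\end{equation}

\begin{theorem}\label{t:1}
For every closed $\mc C\subset\ms P(\ms D)$ and every open $\mc O\subset\ms P(\ms D)$,
\begin{equation*}
 \varlimsup_{N\to\infty}\frac1{s_N}\log\bb P^N(\mu^N\in\mc C)\le-\inf_{\mc C}I,
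 \qquad
 \varliminf_{N\to\infty}\frac1{s_N}\log\bb P^N(\mu^N\in\mc O)\ge-\inf_{\mc O}I .
\end{equation*}
Moreover, $I$ has compact level sets.
\end{theorem}

If $\kappa=0$, applying \eqref{mp} to $\phi$ and $\phi^2$ shows that the martingale
has zero quadratic variation. Approximating the coordinates by regular functions,
we see that $P\in\ms S$ has a drift exactly when its paths are absolutely continuous
and \eqref{energy} is finite, and then $b=\dot X$.

If $d=1$, every drift is centred. Indeed, taking expectations in \eqref{mp} shows
that, for a.e.\ $t$, the function $x\mapsto E_P[b_t|X_t=x]$ is orthogonal to
$\sin\pi kx$ for all $k\ge1$. Hence \emph{for $d=1$ and $\kappa=0$ the rate function
is the Dirichlet energy on all of $\ms S$}.

If $d\ge2$, centring is a real constraint. For instance, for $\kappa=0$ the flow of a
smooth non-zero divergence-free field tangent to the boundary has finite energy and
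infinite rate. Finally, when $\kappa>0$ and $I(P)$ is finite, Girsanov's theorem
identifies it with $\kappa$ times the entropy of $P$ relative to reflected Brownian
motion, the functional studied in \cite{ACLZ}. We shall not use this fact.

For the second result let $d=1$, and number sites and particles from $1$ to $N$. The
state of the process is the permutation $\sigma\in S_N$ that maps each particle to its
site. Let $p_t(\sigma)$ be its distribution at time $t$, and let $W_M(\sigma)$ be the
number of sequences of $M$ adjacent transpositions whose product is $\sigma$. Let
$\pi_\sigma$ be the uniform probability on the $N$ points
$N^{-1}(i-\frac12,\sigma(i)-\frac12)$. A \emph{permuton} is a probability $\gamma$ on
$[0,1]^2$ with uniform marginals. Its least action is
\begin{equation}\label{A}
 \mc A(\gamma):=\inf\Big\{\frac12E_P\int_0^1|\dot X_t|^2\de t:\
 P\text{ incompressible},\ (X_0,X_1)\text{ has law }\gamma\Big\}.
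\end{equation}

\begin{theorem}\label{t:2}
Let $\sigma_N\in S_N$ be such that $\pi_{\sigma_N}$ converges weakly to $\gamma$. Then
$\mc A(\gamma)<\infty$ and the following hold.
\begin{itemize}
\item[(i)] If $N\ll\theta_N\ll N^2/\log N$, then for every $T>0$
\begin{equation*}
 \lim_{N\to\infty}\frac{\theta_N}{N^3}\log p_T(\sigma_N)=-\frac{\mc A(\gamma)}T .
\end{equation*}
For $T=1$, conditionally on the final permutation being $\sigma_N$, the distance of
$\mu^N$ from the set of minimizers in \eqref{A} tends to zero in probability.
\item[(ii)] If $N^2\ll M\ll N^3/\log N$ and $M=M_N$ has the parity of $\sigma_N$, then
\begin{equation*}
 W_M(\sigma_N)=(N-1)^M\exp\Big\{-\frac{N^4}{2M}\big(\mc A(\gamma)+o(1)\big)\Big\}.
\end{equation*}
\end{itemize}
\end{theorem}

Our results do not cover the scale $M\asymp N^2$ of reduced words \cite{St,Da}, at
which the quadratic approximation of the Poisson cost is no longer valid.

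We write $\Ent$ for the relative entropy and often use the entropy inequality
\begin{equation}\label{entineq}
 \tilde{\bb P}(E)\le\frac{\log2+\Ent(\tilde{\bb P}|\bb P)}{\log(1+1/\bb P(E))},
\end{equation}
see \cite[App.~1, \S8]{KL}.

\section{Upper bound}\label{s:up}

We first prove exponential tightness. We then estimate the probability of small
balls by exponential martingales attached to coloured particles, and optimize over
the martingales.

For $n\ge1$ set $t_k=k2^{-n}T$, $0\le k\le2^n$, and partition $\Omega$ into dyadic
cubes of side $2^{-n}$, called \emph{cells}. Let $c(x)$ be the cell of $x$. The
\emph{history} of a path $X$ at time $t_k$ is
\begin{equation*}
 a_k(X):=\big(c(X_{t_0}),\dots,c(X_{t_k})\big).
\end{equation*}
It takes values in a finite set $A_k$. Let $D_nX$ be the step path that jumps at each
$t_k$ to the centre of $c(X_{t_k})$, and set
$\omega_\delta(X)=\sup_{|t-s|\le\delta}|X_t-X_s|$. If $\sqrt d\,2^{-n}\le\epsilon$,
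then for every $\mu\in\ms P(\ms D)$
\begin{equation}\label{disc}
 \mu(\omega_{2^{-n}T}>\epsilon)\le\epsilon\quad\Longrightarrow\quad
 \dist(\mu,\mu\circ D_n^{-1})\le2\epsilon .
\end{equation}

\begin{proposition}[Exponential tightness]\label{p:tight}
For every $L>0$ there is a compact $\mc K\subset\ms P(\ms D)$ such that
$\varlimsup_Ns_N^{-1}\log\bb P^N(\mu^N\notin\mc K)\le-L$.
\end{proposition}

The proof rests on two lemmata. The first is a path-space version of the inequality
for permanents in \cite{CLL}, and is proved by the same semigroup argument.

\begin{lemma}\label{l:dec}
Let $f_z\colon\ms D\to(0,\infty)$, $z\in\Omega_N$, be measurable and bounded away from
$0$ and $\infty$. Then
\begin{equation*}
 \bb E^N\prod_zf_z(X^z)^{1/2}\le\prod_z\big(\bb E^Nf_z(X^z)\big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{lemma}\label{l:osc}
For every $\epsilon>0$,
\begin{equation*}
 \lim_{\delta\downarrow0}\varlimsup_{N\to\infty}\frac1{s_N}
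 \log\bb P^N\big(\mu^N(\omega_\delta>\epsilon)>\epsilon\big)=-\infty .
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:dec}]
Suppose first that each $f_z$ depends only on the position at time $t$. Each particle
is by itself a Markov chain. Let $u_z(s,x)$ be the expectation of $f_z$ for a particle
that is at $x$ at time $s\le t$, and set $U_s=\prod_zu_z(s,X_s^z)^{1/2}$. If the edge
$e$ carries the particles $z,z'$, let $q_e,q_e'$ be the factors by which $u_z,u_{z'}$
are multiplied when $e$ rings. By the backward equations for the $u_z$, the drift of
$U$ is
\begin{equation*}
 \frac{\theta_N}2\,U_s\sum_e\Big\{\sqrt{q_eq_e'}-1-\frac{q_e-1}2-\frac{q_e'-1}2\Big\}\le0 .
\end{equation*}
This proves the inequality, for any initial configuration. By the Markov property and
induction it extends to functions of the positions at finitely many times. The
general case follows by approximation in $L^1$.
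\end{proof}

\begin{proof}[Proof of Lemma \ref{l:osc}]
Let $Y$ be the walk on the line with steps $\pm1/N$, each at rate $\theta_N/2$. Each
coordinate of $X^z$ has the law of the image of $Y$ under the $1$-Lipschitz map that
folds $\bb R$ onto $[0,1]$. For $|\lambda|\le\kappa_NN$,
\begin{equation*}
 E\,e^{\lambda(Y_t-Y_0)/\kappa_N}
 =\exp\Big\{\theta_Nt\Big(\cosh\frac\lambda{\kappa_NN}-1\Big)\Big\}
 \le e^{\lambda^2t/\kappa_N}.
\end{equation*}
Recall that $\kappa_NN\to\infty$. Doob's inequality on the intervals
$[j\delta,(j+2)\delta]$ gives, for $N$ large and all $z$,
\begin{equation*}
 \bb P^N\big(\omega_\delta(X^z)>\epsilon\big)\le C\delta^{-1}e^{-c\epsilon^2/(\delta\kappa_N)},
\end{equation*}
with $c,C$ depending only on $d$ and $T$. Since $\kappa_N$ is bounded, given $L$ this is
at most $e^{-L/\kappa_N}$ for $\delta$ small. Apply Lemma \ref{l:dec} with
$f_z=\exp\{L\kappa_N^{-1}\one_{\{\omega_\delta>\epsilon\}}\}$, whose mean is at most $2$.
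By Markov's inequality the probability in the statement is at most
$2^{N^d/2}e^{-L\epsilon s_N/2}$, and $L$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tight}]
In a complete separable metric space it suffices to find, for each $L$ and $\epsilon$, a
compact set whose $\epsilon$-neighbourhood is missed with exponential rate at least $L$
\cite[Lemma 3.3]{FK}. The probabilities on the finite set $D_n\ms D$ form a compact set.
We conclude by \eqref{disc} and Lemma \ref{l:osc}.
\end{proof}

\subsection*{Coloured particles}
Let $A$ be a finite set, and give each particle a colour in $A$. The colours seen at the
sites form a Markov chain $\eta_t\in A^{\Omega_N}$, with generator $\ms L_N$ and law
$\bb P^N_\eta$ when started from $\eta$. It is reversible for the uniform measure
$\mathfrak m$. Let $\eta^e$ be the configuration after an exchange on $e$. For a family
$G=(G_a)_{a\in A}$ of vector fields and $e=(x,y)$, set
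\begin{equation*}
 [G]_e(\eta):=\text{the $i(e)$-th component of }G_{\eta(x)}(\bar e)-G_{\eta(y)}(\bar e).
\end{equation*}
For regular fields $G_a$ and regular functions $\phi_a$ we have, uniformly in $\eta$,
\begin{align}
 N\sum_e[G]_e&=\sum_x\nabla\cdot G_{\eta(x)}(x)+O(N^{d-2}),\label{sbp}\\
 \sum_x\big\{\phi_{\eta^e(x)}(x)-\phi_{\eta(x)}(x)\big\}
 &=N^{-1}[\nabla\phi]_e+O(N^{-3}).\label{inc}
\end{align}
Both follow from Taylor's formula. In \eqref{sbp} we collect the terms by site, and
there is no boundary contribution because the normal components vanish on
$\partial\Omega$.

For $2\le\ell\le N$, partition $\Omega_N$ into boxes whose sides have between $\ell$ and
$2\ell$ sites. Let $\eta^\ell(x)$ be the vector of the colour frequencies in the box of
$x$. For continuous functions $f_a$ and fixed $\ell$,
\begin{equation}\label{lin}
 \sum_xf_{\eta(x)}(x)=\sum_x\sum_a\eta^\ell_a(x)f_a(x)+o(N^d).
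\end{equation}
For a probability $u$ on $A$ write $\langle G\rangle_u=\sum_au_aG_a$ and
\begin{equation*}
 \Cov_u(G,G')=\langle G\cdot G'\rangle_u-\langle G\rangle_u\cdot\langle G'\rangle_u
 =\frac12\sum_{a,a'}u_au_{a'}(G_a-G_{a'})\cdot(G'_a-G'_{a'}),
\end{equation*}
and $\Var_u(G)=\Cov_u(G,G)$.

\begin{lemma}\label{l:rep}
Let $G,G'$ be families of continuous vector fields on $[t',t'']\times\Omega$, and set
\begin{equation*}
 V^\ell_{G,G'}(t,\eta):=\frac1{N^d}\Big\{\frac12\sum_e[G]_e[G']_e
 -\sum_x\Cov_{\eta^\ell(x)}(G,G')(t,x)\Big\}.
\end{equation*}
For every $\delta>0$ and all large enough $\ell$,
\begin{equation*}
 \lim_{N\to\infty}\frac1{s_N}\log\max_\eta\bb P^N_\eta
 \Big(\Big|\int_{t'}^{t''}V^\ell_{G,G'}(t,\eta_t)\de t\Big|>\delta\Big)=-\infty .
\end{equation*}
\end{lemma}

\begin{proof}
For a box $B$, let $E_B$ be the average over all permutations of the sites of $B$, and set
\begin{equation*}
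 V_B=\frac12\sum_{e\subset B}\big\{[G]_e[G']_e-E_B([G]_e[G']_e)\big\}.
\end{equation*}
Under $E_B$, two given sites carry the distinct colours $a,a'$ with probability
$\eta^\ell_a\eta^\ell_{a'}|B|/(|B|-1)$. A fraction $O(1/\ell)$ of the edges joins
different boxes. Hence
\begin{equation*}
 \Big\|V^\ell_{G,G'}-N^{-d}\sum_BV_B\Big\|_\infty\le C/\ell+o(1),
\end{equation*}
and we choose $\ell$ so that $C/\ell<\delta/4$.

Let $\psi$ have norm one in $L^2(\mathfrak m)$, and set
$\mc D_B=\sum_{e\subset B}\|\psi(\eta^e)-\psi(\eta)\|^2$. Every permutation of $B$ is a
product of a bounded number of exchanges inside $B$, so
$\|\psi-E_B\psi\|\le C_\ell\mc D_B^{1/2}$. Since $E_BV_B=0$,
\begin{equation*}
 |\mathfrak m(V_B\psi^2)|=\big|\mathfrak m\big(V_B[\psi^2-(E_B\psi)^2]\big)\big|
 \le C_\ell\mc D_B^{1/2}.
\end{equation*}
The Dirichlet form of $\psi$ is at least $\frac{\theta_N}4\sum_B\mc D_B$. By the
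Feynman--Kac bound \cite[App.~1, \S7]{KL}, for every $K>0$
\begin{equation*}
\begin{split}
 \log\bb E^N_{\mathfrak m}\exp\Big\{\pm\frac K{\kappa_N}\int_{t'}^{t''}\sum_BV_B\de t\Big\}
 &\le(t''-t')\sum_B\sup_{\mc D\ge0}\Big\{\frac{KC_\ell}{\kappa_N}\mc D^{1/2}-\frac{\theta_N}4\mc D\Big\}\\
 &\le(t''-t')\,K^2C_\ell^2\Big(\frac N{\theta_N}\Big)^2s_N=o(s_N).
\end{split}
\end{equation*}
Moreover $\bb P^N_\eta\le|A|^{N^d}\bb P^N_{\mathfrak m}$. The upper limit of the quantity
in the statement is therefore at most $C\log|A|-K\delta/2$, and $K$ is arbitrary.
\end{proof}

\subsection*{Upper bound on compacts}
A \emph{test function} of level $n$ is a family $H=(H_{k,a})$, $k<2^n$, $a\in A_k$, of
regular functions on $[t_k,t_{k+1}]\times\Omega$. For a path $X$, with $a_k=a_k(X)$, set
\begin{equation*}
\begin{split}
 \Lambda_H(X):=\sum_k\Big\{&H_{k,a_k}(t_{k+1},X_{t_{k+1}})-H_{k,a_k}(t_k,X_{t_k})\\
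 &-\int_{t_k}^{t_{k+1}}\Big(\partial_t+\frac\kappa2\Delta\Big)H_{k,a_k}(t,X_t)\de t\Big\},
\end{split}
\end{equation*}
and $\nabla H_t:=\nabla H_{k,a_k}(t,X_t)$ for $t\in(t_k,t_{k+1}]$. A test function of level
$n$ can be viewed as one of level $n+1$ without changing $\Lambda_H$ or $\nabla H$. Test
functions thus form a linear space. For a continuous vector field $g$ on
$[0,T]\times\Omega$, let
\begin{equation*}
 I_{H,g}(\mu):=E_\mu\Big[\Lambda_H-\frac12\int_0^T|\nabla H_t-g(t,X_t)|^2\de t\Big].
\end{equation*}
The integrand is bounded. It is continuous at every continuous path that avoids the
boundaries of the cells at the times $t_k$. Hence $I_{H,g}$ is continuous at every point
of $\ms S$.

\begin{lemma}\label{l:ball}
For all $P\in\ms S$, $H$ and $g$,
\begin{equation*}
 \lim_{\epsilon\downarrow0}\varlimsup_{N\to\infty}\frac1{s_N}
 \log\bb P^N\big(\dist(\mu^N,P)<\epsilon\big)\le-I_{H,g}(P).
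\end{equation*}
\end{lemma}

\begin{proof}
During $[t_k,t_{k+1}]$, colour the particle $z$ by $a_k(X^z)$, and let
$\Phi_k(t,\eta)=\kappa_N^{-1}\sum_xH_{k,\eta(x)}(t,x)$. By the Markov property,
\begin{equation*}
 \bb M:=\prod_k\exp\Big\{\Phi_k(t,\eta_t)\Big|_{t_k}^{t_{k+1}}
 -\int_{t_k}^{t_{k+1}}e^{-\Phi_k}(\partial_t+\ms L_N)e^{\Phi_k}\de t\Big\}
\end{equation*}
has mean one. By \eqref{inc}, the increments of $\Phi_k$ are of order
$1/(\kappa_NN)\to0$. Expanding the exponential and using \eqref{sbp},
\begin{equation*}
 \frac1{s_N}e^{-\Phi_k}\ms L_Ne^{\Phi_k}
 =\frac\kappa{2N^d}\sum_x\Delta H_{k,\eta(x)}(t,x)+\frac1{4N^d}\sum_e[\nabla H_k]_e^2+o(1).
\end{equation*}
For every $u$ we have $\Var_u(\nabla H_k)\le\sum_au_a|\nabla H_{k,a}-g|^2$. Hence, by
\eqref{lin},
\begin{equation*}
 \frac1{4N^d}\sum_e[\nabla H_k]_e^2\le\frac12V^\ell_{\nabla H_k,\nabla H_k}
 +\frac1{2N^d}\sum_x|\nabla H_{k,\eta(x)}-g|^2(t,x)+o(1).
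\end{equation*}
Fix $\delta>0$. By Lemma \ref{l:rep}, outside an event of probability $e^{-L_Ns_N}$ with
$L_N\to\infty$, we have $\log\bb M\ge s_N(I_{H,g}(\mu^N)-\delta)$. The claim follows from
Markov's inequality and the continuity of $I_{H,g}$ at $P$.
\end{proof}

\begin{proposition}[Variational bound on the rate function]\label{p:var}
For $P\in\ms S$,
\begin{equation*}
 I(P)\le\hat I(P):=\sup_{H,g}I_{H,g}(P).
\end{equation*}
\end{proposition}

\begin{proof}
We may assume $\hat I(P)<\infty$. Let $\bb H$ be the Hilbert space of the predictable
processes in $L^2(\de t\otimes P)$. Let $\bb H_0$ be the closed subspace of the processes
$g(t,X_t)$, in which those with $g$ continuous are dense. Let $\Pi$ be the projection onto
$\bb H_0^\perp$. Optimizing over $g$ and then over the multiples of $H$ gives
\begin{equation*}
 |E_P\Lambda_H|\le\sqrt{2\hat I(P)}\,\|\Pi\nabla H\| .
\end{equation*}
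By the Riesz theorem there is $b\in\bb H_0^\perp$ such that $\|b\|^2\le2\hat I(P)$ and
$E_P\Lambda_H=\langle b,\nabla H\rangle$ for all $H$.

Given $j<j'$, $a\in A_j$ and a regular $\phi$, choose $H$ equal to $\phi$ on $[t_j,t_{j'}]$
for the histories that begin with $a$, and equal to zero otherwise. We find that the
increment of \eqref{mp} over $[t_j,t_{j'}]$ is orthogonal to the event $\{a_j=a\}$. For a
fixed dyadic time, as $n$ grows, these events generate the past of a continuous path. Hence
\eqref{mp} is a martingale along dyadic times, and by continuity along all times. So $b$
is a drift. It is centred because $b\perp\bb H_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}: upper bound]
The paths charged by $\mu^N$ have jumps of size $1/N$, and its one-time marginals are
uniform on $\Omega_N$. Thus every limit of possible values of $\mu^N$ lies in $\ms S$, and
each $P\notin\ms S$ has a neighbourhood that $\mu^N$ avoids for $N$ large. For $P\in\ms S$
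we use Lemma \ref{l:ball} and Proposition \ref{p:var}. A finite covering gives the upper
bound for compact sets, and Proposition \ref{p:tight} extends it to closed sets.
\end{proof}

\section{Lower bound}\label{s:low}

We show first that every smooth positive solution of \eqref{bal} is the typical behaviour
of a perturbed process, at cost \eqref{J}. Next we regularize an arbitrary solution by
convolution. Finally we chain these perturbations along the times $t_k$.

\begin{definition}
Let $A$ be finite. A pair $(\rho,w)=(\rho_a,w_a)_{a\in A}$ on $[t',t'']\times\Omega$ is
\emph{admissible} if $\rho_a\ge0$ is weakly continuous in time, $\mc J(\rho,w)<\infty$, and
\eqref{bal} holds, with the first equation tested against regular functions. It is
\emph{nice} if, in addition, all $\rho_a,w_a$ are regular and all $\rho_a$ are strictly
positive.
\end{definition}

In \eqref{J}, $|w|^2/\rho$ is $0$ if $\rho=w=0$, and $+\infty$ if $\rho=0\ne w$.

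\subsection*{Perturbed interchange processes}
Given a nice pair, set $G_a=w_a/\rho_a$. In the perturbed process the edge $e$ rings at
rate
\begin{equation}\label{rates}
 r_e(t,\eta):=\frac{\theta_N}2+\frac N2[G(t)]_e(\eta),
\end{equation}
which is positive for $N$ large. Let $\nu_t$ be the product measure on $A^{\Omega_N}$ whose
marginal at $x$ is $\rho(t,x)$.

\begin{proposition}\label{p:lln}
Let $\tilde{\bb P}^N$ and $\bb P^N$ be the laws on $[t',t'']$ of the perturbed and of the
unperturbed process, started from the same distribution. Let $\alpha_t$ be the law of
$\eta_t$ under $\tilde{\bb P}^N$. If $\Ent(\alpha_{t'}|\nu_{t'})=o(N^d)$, then
$\Ent(\alpha_t|\nu_t)=o(N^d)$ for all $t\in[t',t'']$, and
\begin{equation*}
 \lim_{N\to\infty}\frac1{s_N}\Ent(\tilde{\bb P}^N|\bb P^N)=\mc J(\rho,w).
\end{equation*}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1 - Replacement.}
By Girsanov's formula for jump processes, and since $N/\theta_N\to0$,
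\begin{equation}\label{gir}
\begin{split}
 \Ent(\tilde{\bb P}^N|\bb P^N)
 &=\tilde{\bb E}^N\int_{t'}^{t''}\sum_e\Big\{r_e\log\frac{2r_e}{\theta_N}-r_e+\frac{\theta_N}2\Big\}\de t\\
 &=s_N\Big\{\tilde{\bb E}^N\int_{t'}^{t''}\frac1{4N^d}\sum_e[G]_e^2\de t+o(1)\Big\}.
\end{split}
\end{equation}
This is $O(s_N)$. The functions $V^\ell$ of Lemma \ref{l:rep} are uniformly bounded, so by
that lemma and \eqref{entineq}
\begin{equation}\label{rept}
 \lim_{\ell\to\infty}\varlimsup_{N\to\infty}\tilde{\bb E}^N
 \Big|\int_{t'}^tV^\ell_{G',G''}(s,\eta_s)\de s\Big|=0
\end{equation}
for every $t$ and all continuous families $G',G''$.

\smallskip\noindent{\bf Step 2 - Entropy production.}
Set $h_N(t)=N^{-d}\Ent(\alpha_t|\nu_t)$, which is bounded because $\rho$ is bounded below.
The forward equation and the inequality $\log q\le q-1$ give
$h_N'(t)\le N^{-d}\alpha_t(\Gamma_t)$, where
\begin{equation*}
 \Gamma_t(\eta)=\sum_e\Big\{r_e(t,\eta^e)\frac{\nu_t(\eta^e)}{\nu_t(\eta)}-r_e(t,\eta)\Big\}
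 -\partial_t\log\nu_t(\eta).
\end{equation*}
Let $\lambda_a=\log\rho_a$. By \eqref{inc}, the ratio $\nu_t(\eta^e)/\nu_t(\eta)$ is
$\exp\{N^{-1}[\nabla\lambda]_e+O(N^{-3})\}$. Also $[G]_e(\eta^e)=-[G]_e(\eta)$. The term of
the edge $e$ is therefore
\begin{equation*}
 \frac{\kappa_NN}2[\nabla\lambda]_e+\frac{\kappa_N}4[\nabla\lambda]_e^2
 -N[G]_e-\frac12[G]_e[\nabla\lambda]_e+O(1/N).
\end{equation*}
By \eqref{sbp} and \eqref{lin}, for fixed $\ell$,
\begin{equation}\label{gam}
 \frac{\Gamma_t}{N^d}=\frac1{N^d}\sum_xF(t,x,\eta^\ell(x))
 +\frac\kappa2V^\ell_{\nabla\lambda,\nabla\lambda}-V^\ell_{G,\nabla\lambda}+o(1),
\end{equation}
where
\begin{equation*}
 F(t,x,u)=\Big\langle\frac\kappa2\Delta\lambda-\nabla\cdot G-\partial_t\lambda\Big\rangle_u
 +\frac\kappa2\Var_u(\nabla\lambda)-\Cov_u(G,\nabla\lambda).
\end{equation*}
The balance equation reads
\begin{equation*}
 \partial_t\lambda_a=\frac\kappa2\big(\Delta\lambda_a+|\nabla\lambda_a|^2\big)
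 -\nabla\cdot G_a-G_a\cdot\nabla\lambda_a .
\end{equation*}
Substituting, we get
\begin{equation*}
 F(t,x,u)=\langle G\rangle_u\cdot\langle\nabla\lambda\rangle_u
 -\frac\kappa2|\langle\nabla\lambda\rangle_u|^2 .
\end{equation*}
At $u=\rho(t,x)$ the two constraints in \eqref{bal} give
$\langle G\rangle_u=\sum_aw_a=0$ and $\langle\nabla\lambda\rangle_u=\sum_a\nabla\rho_a=0$.
Hence
\begin{equation}\label{quad}
 |F(t,x,u)|\le C|u-\rho(t,x)|^2 .
\end{equation}

\smallskip\noindent{\bf Step 3 - Conclusion.}
Under $\nu_t$ the boxes are independent. By Hoeffding's inequality there is $c>0$, depending
only on $|A|$, such that $\nu_t(\exp\{c|B|\,|\eta^\ell-\nu_t(\eta^\ell)|^2\})\le2$ in each box
$B$. The variational formula for the entropy then yields
\begin{equation}\label{conc}
 \alpha_t\Big(\frac1{N^d}\sum_x|\eta^\ell(x)-\rho(t,x)|^2\Big)\le C\big(h_N(t)+\ell^{-d}\big)+o(1).
\end{equation}
Let $h=\varlimsup_Nh_N$. Integrate the bound on $h_N'$, use \eqref{gam}, \eqref{quad},
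\eqref{conc} and \eqref{rept}, and let $N\to\infty$ and then $\ell\to\infty$. By Fatou's lemma,
$h(t)\le C\int_{t'}^th(s)\de s$, so $h=0$. Finally, by \eqref{rept} and \eqref{conc}, the last
expression in braces in \eqref{gir} converges to $\frac12\iint\Var_\rho(G)$. This equals
$\mc J(\rho,w)$ because $\langle G\rangle_\rho=0$.
\end{proof}

\subsection*{Approximating admissible pairs}
We write $\|\rho\|_1=\sum_a\int_\Omega|\rho_a|\de x$.

\begin{proposition}\label{p:app}
For every admissible $(\rho,w)$ and every $\delta>0$ there is a nice $(\tilde\rho,\tilde w)$ such
that $\mc J(\tilde\rho,\tilde w)\le\mc J(\rho,w)$ and
$\|\tilde\rho(t)-\rho(t)\|_1\le\delta$ for $t=t'$ and $t=t''$.
\end{proposition}

\begin{proof}
Extend $\rho$ and $w$ to the torus $\bb R^d/2\bb Z^d$, with the parities of regular functions
and fields. Symmetrizing a test function shows that \eqref{bal} holds on the torus in the sense
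of distributions. For $t>t''$, set $w=0$ and let $\rho$ solve
$\partial_t\rho=\frac\kappa2\Delta\rho$. This preserves \eqref{bal} and adds no cost.

Let $g_\epsilon$ be the periodic Gaussian kernel of variance $\epsilon$, and let $\chi$ be a
smooth probability density supported in $[0,\epsilon']$. Define
\begin{equation*}
 (\tilde\rho_a,\tilde w_a)(t)=(1-\epsilon)\int\chi(s)\,g_\epsilon*(\rho_a,w_a)(t+s)\de s
 +\epsilon\Big(\frac1{|A|},0\Big).
\end{equation*}
This pair is regular and $\tilde\rho_a>0$. It satisfies \eqref{bal}, since those conditions are
affine and invariant under translations. The map $(\rho,w)\mapsto|w|^2/\rho$ is convex, so
Jensen's inequality gives $\mc J(\tilde\rho,\tilde w)\le\mc J(\rho,w)$.

For $t=t',t''$ we have $g_\epsilon*\rho(t)\to\rho(t)$ in $L^1$ as $\epsilon\to0$. For fixed
$\epsilon$, the map $t\mapsto g_\epsilon*\rho(t)$ is continuous in $L^1$. It remains to choose
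first $\epsilon$ and then $\epsilon'$ small.
\end{proof}

\subsection*{Chaining the perturbations}
Fix $n$, and write $a_*=a_{2^n}$ for the complete history.

\begin{proposition}\label{p:hist}
If $I(P)<\infty$, then for every $\epsilon>0$
\begin{equation*}
 \varliminf_{N\to\infty}\frac1{s_N}\log\bb P^N
 \Big(\sum_a\big|\mu^N(a_*=a)-P(a_*=a)\big|<\epsilon\Big)\ge-I(P).
\end{equation*}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1 - Densities and flows.}
Let $b$ be the drift of $P$. For $k<2^n$, $a\in A_k$ and $t\in[t_k,t_{k+1}]$, set
\begin{equation*}
 \rho^k_a(t,x)=P(a_k=a\,|\,X_t=x),\qquad
 w^k_a(t,x)=E_P\big[b_t\one_{\{a_k=a\}}\,\big|\,X_t=x\big].
\end{equation*}
The event $\{a_k=a\}$ is determined at time $t_k$, and $X_t$ is uniform. So \eqref{mp} gives the
first equation in \eqref{bal}. The second is clear, and the third holds because $b$ is centred.
By the Cauchy--Schwarz inequality,
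\begin{equation}\label{sumJ}
 \sum_k\mc J(\rho^k,w^k)\le I(P).
\end{equation}
The pairs $(\rho^k,w^k)$ are thus admissible. Let $A_{-1}$ be a single point, and $\rho^{-1}=1$.
For $a\in A_{k-1}$ and a cell $c$,
\begin{equation}\label{comp}
 \rho^k_{(a,c)}(t_k,x)=\rho^{k-1}_a(t_k,x)\one_c(x).
\end{equation}

Fix $\delta>0$, and let $(\tilde\rho^k,\tilde w^k)$ be the nice pairs given by Proposition
\ref{p:app}. With $\tilde\rho^{-1}=1$, set
\begin{equation*}
 \hat\rho^k_{(a,c)}(x)=\tilde\rho^{k-1}_a(t_k,x)\one_c(x),\qquad0\le k\le2^n .
\end{equation*}
By \eqref{comp},
\begin{equation}\label{err}
 \|\hat\rho^k-\tilde\rho^k(t_k)\|_1\le2\delta\quad(k<2^n),\qquad
 \sum_a\Big|\int_\Omega\hat\rho^{2^n}_a\de x-P(a_*=a)\Big|\le\delta .
\end{equation}

\smallskip\noindent{\bf Step 2 - Recolouring.}
We give the particles auxiliary colours, which lie in $A_k$ between $t_k$ and $t_{k+1}$. At time
$t_k$, a particle at $x$ with colour $a$ first takes the colour $(a,c(x))$. If $k<2^n$, this
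colour is then resampled, independently at different sites, with the kernel of a maximal coupling
of the probabilities $\hat\rho^k(x)$ and $\tilde\rho^k(t_k,x)$. We say that the particle is
\emph{altered} if the resampling changes its colour.

We extend $\bb P^N$ to carry these colours, which do not affect the motion. Let
$\tilde{\bb P}^N$ be the law with the same recolouring rule, in which the edges ring on
$[t_k,t_{k+1}]$ at the rates \eqref{rates} of $(\tilde\rho^k,\tilde w^k)$.

The recolouring at $t_k$ maps the product measure with profile $\tilde\rho^{k-1}(t_k)$ to the one
with profile $\tilde\rho^k(t_k)$, and a Markov kernel does not increase relative entropy. By
induction, Proposition \ref{p:lln} applies on every interval. The chain rule for the entropy and
\eqref{sumJ} give
\begin{equation}\label{totent}
 \lim_{N\to\infty}\frac1{s_N}\Ent(\tilde{\bb P}^N|\bb P^N)
 =\sum_k\mc J(\tilde\rho^k,\tilde w^k)\le I(P).
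\end{equation}

\smallskip\noindent{\bf Step 3 - Colours and histories.}
Suppose the colours just before $t_k$ had exactly the product law with profile
$\tilde\rho^{k-1}(t_k)$. Then particles would be altered independently. The profiles are piecewise
continuous, so by \eqref{err} their expected fraction would be at most $\delta+o(1)$. The fraction
would exceed $2\delta$ with probability at most $e^{-c_\delta N^d}$.

Under $\tilde{\bb P}^N$, the joint law of the colours before and after $t_k$ has entropy $o(N^d)$
relative to the one just described. By \eqref{entineq}, with $\tilde{\bb P}^N$-probability tending
to one, at most a fraction $2^{n+1}\delta$ of the particles is ever altered. In the same way, the
frequencies of the final colours converge in probability to $\int_\Omega\hat\rho^{2^n}\de x$.

The final colour of a particle that is never altered is its history $a_*$. By \eqref{err}, if
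$(2^{n+2}+2)\delta<\epsilon$, the event $E_N$ in the statement satisfies
$\tilde{\bb P}^N(E_N)\to1$. We conclude by \eqref{entineq} and \eqref{totent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}: lower bound]
Let $I(P)<\infty$ and $\epsilon>0$. By Lemma \ref{l:osc} and the continuity of the paths of $P$,
we can choose $n$ so that $\sqrt d\,2^{-n}\le\epsilon$, $P(\omega_{2^{-n}T}>\epsilon)\le\epsilon$,
and
\begin{equation*}
 \varlimsup_N\frac1{s_N}\log\bb P^N\big(\mu^N(\omega_{2^{-n}T}>\epsilon)>\epsilon\big)<-I(P).
\end{equation*}
The path $D_nX$ is a function of $a_*(X)$. So on the event of Proposition \ref{p:hist} we have
$\dist(\mu^N\circ D_n^{-1},P\circ D_n^{-1})\le\epsilon$. By \eqref{disc},
\begin{equation*}
 \varliminf_N\frac1{s_N}\log\bb P^N\big(\dist(\mu^N,P)\le5\epsilon\big)\ge-I(P),
\end{equation*}
which is the lower bound.

Comparing with Lemma \ref{l:ball} gives $\hat I\le I$, hence $I=\hat I$ on $\ms S$. Thus $I$ is a
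supremum of continuous functions on the closed set $\ms S$, and is lower semicontinuous. The lower
bound and exponential tightness imply that its level sets are compact.
\end{proof}

\section{Projection on the final permutation}

In this section $d=1$ and $\kappa=0$, so $s_N=N^3/\theta_N$, and we write $\theta$ for $\theta_N$.
The law of $(X_0,X_T)$ depends continuously on $\mu\in\ms P(\ms D)$. The contraction principle and
a rescaling of time give the following.

\begin{corollary}\label{c:perm}
When $\sigma$ has law $p_T$, the measure $\pi_\sigma$ satisfies a large deviation principle with
speed $s_N$ and good rate function $\mc A/T$, set equal to $+\infty$ outside the permutons.
\end{corollary}

To reach one given permutation we must show that small corrections are cheap. From now on we assume
$N\ll\theta\ll N^2/\log N$. Then $\log N!=o(s_N)$, and for every $c>0$ the quantity
$e^{-cN^2/\theta}$ decays faster than any power of $N$. The transition probabilities
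$p_t(\sigma,\sigma')=p_t(\sigma'\sigma^{-1})$ are symmetric.

\subsection*{Biased exchanges}
We use two facts. First, let $0<\beta\le1$, and let $\tilde{\bb P}$ be a process on $[0,t]$ in which
at any time at most $K$ edges have rate $\frac\theta2e^{\pm\beta}$, and the others have rate
$\frac\theta2$. By Girsanov's formula, the second moment of $\de\tilde{\bb P}/\de\bb P^N$ is at most
$\exp\{\frac\theta2(e^\beta-1)^2Kt\}$. By the Cauchy--Schwarz inequality, for every event $E$
\begin{equation}\label{cs}
 \bb P^N(E)\ge\tilde{\bb P}(E)^2\,e^{-2\theta\beta^2Kt}.
\end{equation}

Second, suppose that some particles are marked. Suppose that a marked particle exchanges with an
unmarked left neighbour at rate $\frac\theta2e^\beta$, and with an unmarked right neighbour at rate
$\frac\theta2e^{-\beta}$. Let $h_t(x)$ be the number of marked particles at sites larger than $x$, and
set $Z_t(x)=\exp\{\beta(2h_t(x)+x)\}$, $0\le x\le N$. This is G\"artner's transform \cite{Ga}. The
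values $Z_t(0)$ and $Z_t(N)$ are constant in time. Checking the four possible markings of the sites
$x,x+1$ shows that $v=\tilde{\bb E}Z$ solves
\begin{equation}\label{hc}
 \partial_tv(x)=\frac\theta2\big\{v(x-1)+v(x+1)-2v(x)\cosh\beta\big\},\qquad0<x<N .
\end{equation}
This equation obeys the comparison principle. The functions $e^{\pm\beta x}$ are stationary solutions,
and $e^{-\theta\beta^2t/2}$ is a supersolution.

The coupling in the next proof is the usual one for biased card shuffling, see \cite{Wi,LP}. In both
lemmata $C$ is an absolute constant, and the threshold for $N$ does not depend on $\sigma,\sigma'$.

\begin{lemma}\label{l:max}
Fix $\delta,t>0$. For $N$ large, if $|\sigma(i)-\sigma'(i)|\le\delta N$ for all $i$, then
\begin{equation*}
 p_{2t}(\sigma,\sigma')\ge\exp\{-C\delta^2s_N/t\}.
\end{equation*}
\end{lemma}

\begin{proof}
Relabelling the particles, we may take $\sigma'=\id$. Set $\beta=8\delta N/(\theta t)$, which tends to
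zero. Consider the chain in which each edge puts its two labels in increasing order at rate
$\frac\theta2e^\beta$, and in decreasing order at rate $\frac\theta2e^{-\beta}$. Let $\tilde p$ be its
transition function. The chain is reversible for the probability $\varpi$ proportional to
$e^{-2\beta\,\mathrm{inv}}$, where $\mathrm{inv}$ counts inversions. In particular $\varpi(\id)\ge1/N!$.

Run two copies, from $\sigma$ and from $\id$, with the same clocks. Fix $k$ and mark the labels
$1,\dots,k$. Let $h,Z$ and $h',Z'$ be the corresponding functions for the two copies. An update on the
edge $(x,x+1)$ replaces $h(x)$ by
\begin{equation*}
 \max\{h(x+1),h(x-1)-1\}\quad\text{or}\quad\min\{h(x-1),h(x+1)+1\},
\end{equation*}
according to its type. Both maps are monotone. Since $h'_0(x)=(k-x)_+$ is the smallest possible height,
we have $h\ge h'$ and $Z'\ge e^{\beta k}$ at all times.

Let $L=\lfloor\delta N\rfloor$. If $|x-k|\ge L$ then $h_0(x)=h_0'(x)$. Otherwise $h_0(x)\le k-x+L$, so
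$Z_0(x)\le e^{\beta(k+3L)}$. The function $\tilde{\bb E}(Z-Z')$ solves \eqref{hc} with zero boundary
values, and is therefore at most $e^{\beta(k+3L)-\theta\beta^2t/2}$ at time $t$. Where $h_t\ne h_t'$ we
have $Z_t-Z_t'\ge2\beta e^{\beta k}$. The heights for all $k$ determine the permutation. Summing over
$k$ and $x$, the two copies differ at time $t$ with probability at most
\begin{equation*}
 \frac{N^2}{2\beta}\,e^{3\beta L-\theta\beta^2t/2}\le\frac{N^2}{2\beta}\,e^{-8\delta^2N^2/(\theta t)},
\end{equation*}
which is less than $1/2$ for $N$ large. By reversibility and the Cauchy--Schwarz inequality,
\begin{equation*}
\begin{split}
 \tilde p_{2t}(\sigma,\id)&=\varpi(\id)\sum_\zeta\frac{\tilde p_t(\sigma,\zeta)\,\tilde p_t(\id,\zeta)}{\varpi(\zeta)}\\
 &\ge\varpi(\id)\Big(\sum_\zeta\min\{\tilde p_t(\sigma,\zeta),\tilde p_t(\id,\zeta)\}\Big)^2\ge\frac1{4N!}.
\end{split}
\end{equation*}
We conclude by \eqref{cs} on $[0,2t]$, with $K=N$.
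\end{proof}

\begin{lemma}\label{l:few}
Fix $\delta\in(0,1/4)$ and $t>0$. For $N$ large, if the set
$U=\{i:|\sigma(i)-\sigma'(i)|>\delta N\}$ has at most $\delta N$ elements, then
\begin{equation*}
 p_{4t}(\sigma,\sigma')\ge\exp\{-C\delta s_N/t\}.
\end{equation*}
\end{lemma}

\begin{proof}
For $\xi\in S_N$, let $\mc G(\xi)$ be the set of the $\zeta\in S_N$ such that $\zeta(i)\le3\delta N$ for
$i\in U$ and $|\zeta(i)-\xi(i)|\le2\delta N$ for $i\notin U$. We claim that
\begin{equation}\label{G}
 p_t(\xi,\mc G(\xi))\ge\tfrac14\exp\{-256\,\delta s_N/t\}.
\end{equation}
If $\zeta\in\mc G(\sigma)$ and $\zeta'\in\mc G(\sigma')$, then $|\zeta(i)-\zeta'(i)|\le5\delta N$ for all
$i$. So \eqref{G}, Lemma \ref{l:max} and the symmetry of $p_t$ imply the statement.

To prove \eqref{G}, mark the particles in $U$ and set $\beta=8N/(\theta t)$. Bias the exchanges between
marked and unmarked particles as in the derivation of \eqref{hc}, and leave all other rates unchanged. By
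\eqref{cs} with $K=2|U|$, it suffices to show that the biased process started from $\xi$ lies in
$\mc G(\xi)$ at time $t$ with probability tending to one.

Consider first the marked particles. The function $\tilde{\bb E}Z(x)-e^{\beta x}$ solves \eqref{hc}. It
vanishes at $x=N$, is at most $e^{2\beta|U|}$ at $x=0$, and is initially at most $e^{3\beta N}$. At time
$t$ it is therefore at most $e^{\beta(2|U|-x)}+e^{3\beta N-\theta\beta^2t/2}$. Since
$Z_t(x)-e^{\beta x}\ge2\beta e^{\beta x}\one_{\{h_t(x)\ge1\}}$, for $x=\lceil2\delta N\rceil$ we get
\begin{equation*}
 \tilde{\bb P}\big(h_t(x)\ge1\big)\le\frac1{2\beta}
 \Big(e^{-16\delta N^2/(\theta t)}+e^{-8N^2/(\theta t)}\Big)\longrightarrow0 .
\end{equation*}

Next, rank the unmarked particles from left to right. The set of the marked sites evolves autonomously.
Given its trajectory, the ranks $j$ and $j+1$ are exchanged at a deterministic rate $c_s(j)$, equal to
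$\theta/2$ when the two particles are adjacent and to $0$ otherwise. The rank of a given particle is thus a
random walk with symmetric time-dependent rates, started from some $j_0$. Let $q_s(j)$ be its law. Following
Davies \cite{Dav}, set $y_s(j)=e^{\lambda(j-j_0)}q_s(j)$. Then
\begin{equation*}
\begin{split}
 \frac12\frac{\de}{\de s}\sum_jy(j)^2
 &=-\sum_jc_s(j)\big\{y(j)^2+y(j+1)^2-2y(j)y(j+1)\cosh\lambda\big\}\\
 &\le\theta(\cosh\lambda-1)\sum_jy(j)^2 .
\end{split}
\end{equation*}
Hence $q_t(j)\le e^{-\lambda(j-j_0)+\theta t\lambda^2}$ for $|\lambda|\le1$. Taking
$\lambda=\pm\delta N/(2\theta t)$ and summing over particles and ranks, some rank changes by more than
$\delta N$ with probability at most $N^2e^{-\delta^2N^2/(4\theta t)}$, which tends to zero. The position of
an unmarked particle exceeds its rank by a number between $0$ and $|U|$. This proves \eqref{G}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
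(i) Corollary \ref{c:perm} and the lower semicontinuity of $\mc A$ give
\begin{equation*}
 \varlimsup_Ns_N^{-1}\log p_T(\sigma_N)\le-\mc A(\gamma)/T .
\end{equation*}
Lemma \ref{l:max} with $\delta=1$ then shows that $\mc A(\gamma)<\infty$.

For the converse, fix $\delta\in(0,1/4)$ and $t\in(0,T/8)$. Let $d_1$ be the Wasserstein distance associated
with the $\ell^1$ norm on the square. There are $N!=e^{o(s_N)}$ permutations. So by the lower bound in
Corollary \ref{c:perm}, for $N$ large there is $\sigma_N'$ with
\begin{equation*}
 d_1(\pi_{\sigma_N},\pi_{\sigma_N'})\le\delta^2,\qquad
 p_{T-8t}(\sigma_N')\ge\exp\Big\{-s_N\Big(\frac{\mc A(\gamma)}{T-8t}+o(1)\Big)\Big\}.
\end{equation*}
By Birkhoff's theorem, the distance $d_1$ is attained by a bijection between the atoms. That is, there is
$\tau_1\in S_N$ such that
\begin{equation*}
 \sum_i\big\{|\tau_1(i)-i|+|\sigma_N'(\tau_1(i))-\sigma_N(i)|\big\}\le\delta^2N^2 .
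\end{equation*}
Define $\tau_2$ by $\sigma_N=\tau_2\sigma_N'\tau_1$. Each of $\tau_1,\tau_2$ displaces at most $\delta N$ points
by more than $\delta N$. By Lemma \ref{l:few},
\begin{equation*}
\begin{split}
 p_T(\sigma_N)&\ge p_{4t}(\tau_1)\,p_{T-8t}(\sigma_N')\,p_{4t}(\tau_2)\\
 &\ge\exp\Big\{-s_N\Big(\frac{\mc A(\gamma)}{T-8t}+\frac{2C\delta}t+o(1)\Big)\Big\}.
\end{split}
\end{equation*}
Letting $N\to\infty$, then $\delta\to0$ and then $t\to0$, we obtain the limit in (i).

Now let $T=1$, and let $\mc O$ be an open neighbourhood of the set of minimizers. Consider the closed set of
the $P\notin\mc O$ for which the law of $(X_0,X_1)$ is within $\delta$ of $\gamma$. Since $I$ has compact level
sets, its infimum on this set exceeds $\mc A(\gamma)$ when $\delta$ is small. Dividing the upper bound of Theorem
\ref{t:1} by $p_1(\sigma_N)$ shows that the conditional probability of $\{\mu^N\notin\mc O\}$ tends to zero.

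\smallskip
(ii) Choose $\theta=2M/(N-1)$. Then (i) applies, $s_N\sim N^4/(2M)$, and $s_N=o(M)$. Let
$q_K=W_K/(N-1)^K$. We have $p_t=E\,q_{K_t}$, where $K_t$ is a Poisson variable with mean $tM$. By symmetry,
$q_{2j}(\id)=\sum_\sigma q_j(\sigma)^2\ge1/N!$. Hence $q_{K+2j}\ge q_K/N!$ for all $j\ge0$. Also
$q_K(\sigma_N)=0$ unless $K$ has the parity of $M$. It follows that, for $\delta\in(0,1)$ and $N$ large,
\begin{equation*}
 p_{1-\delta}(\sigma_N)\le N!\,q_M(\sigma_N)+e^{-c_\delta M},\qquad
 p_{1+\delta}(\sigma_N)\ge\frac{q_M(\sigma_N)}{3\,N!}.
\end{equation*}
Here we used that $K_{1-\delta}>M$ has probability at most $e^{-c_\delta M}$, and that $K_{1+\delta}$ is at least
$M$ and has the parity of $M$ with probability tending to $1/2$. Apply (i) and let $\delta\to0$.
\end{proof}

\subsection*{Example: the reverse permutation}
Let $\sigma_N(i)=N+1-i$. In this case the minimizer in \eqref{A} is known \cite{Br,RVV}; we recall the argument.
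The path $Y=X-\frac12$ satisfies $Y_1=-Y_0$, so $\int_0^1\dot Y^2\ge\pi^2\int_0^1Y^2$. Equality holds only for
$Y_t=\xi\cos\pi t+\xi'\sin\pi t$. Incompressibility gives $E_PY_t^2=1/12$. For a path of this form it also fixes
all the one-dimensional projections of $(\xi,\xi')$, which must then be distributed as the planar projection of a
uniform point on the sphere of radius $1/2$. Thus $\mc A=\pi^2/24$ and the minimizer is unique.

By Theorem \ref{t:2}, for $N^2\ll M\ll N^3/\log N$ with $M\equiv\binom N2$ modulo $2$, the number of sequences of
$M$ adjacent transpositions that exactly reverse $N$ objects is
\begin{equation*}
 (N-1)^M\exp\Big\{-\frac{\pi^2N^4}{48M}\big(1+o(1)\big)\Big\}.
\end{equation*}
Moreover, for $N\ll\theta_N\ll N^2/\log N$, the empirical measure of the interchange process conditioned on exact
reversal converges to the law of these random sine curves. In \cite{KV} the corresponding statements are obtained
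for approximate reversal.

\begin{thebibliography}{99}

\bibitem{AHRV} O.~Angel, A.~E.~Holroyd, D.~Romik, B.~Vir\'ag,
\emph{Random sorting networks}, Adv. Math. 215 (2007).

\bibitem{ACLZ} M.~Arnaudon, A.~B.~Cruzeiro, C.~L\'eonard, J.-C.~Zambrini,
\emph{An entropic interpolation problem for incompressible viscous fluids},
Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020).

\bibitem{BBBO} G.~Basile, D.~Benedetto, L.~Bertini, C.~Orrieri,
\emph{Large deviations for Kac-like walks}, J. Stat. Phys. 184 (2021); arXiv:2101.05481.

\bibitem{Br} Y.~Brenier, \emph{The least action principle and the related concept of generalized
flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989).

\bibitem{CLL} E.~Carlen, E.~H.~Lieb, M.~Loss,
\emph{An inequality of Hadamard type for permanents}, Methods Appl. Anal. 13 (2006).

\bibitem{CRW} F.~Casini, F.~Redig, H.~van Wiechen,
\emph{A large deviation principle for the multispecies stirring process}, arXiv:2410.20857.

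\bibitem{Da} D.~Dauvergne, \emph{The Archimedean limit of random sorting networks},
J. Amer. Math. Soc. 35 (2022).

\bibitem{Dav} E.~B.~Davies, \emph{Large deviations for heat kernels on graphs},
J. London Math. Soc. 47 (1993).

\bibitem{FGH} B.~Fehrman, B.~Gess, D.~Heydecker,
\emph{Matching large deviation bounds of the zero-range process in the whole space}, arXiv:2507.23452.

\bibitem{FK} J.~Feng, T.~G.~Kurtz, \emph{Large deviations for stochastic processes},
Amer. Math. Soc., 2006.

\bibitem{Ga} J.~G\"artner, \emph{Convergence towards Burgers' equation and propagation of chaos for
weakly asymmetric exclusion processes}, Stochastic Process. Appl. 27 (1988).

\bibitem{He} D.~Heydecker, \emph{Large deviations of Kac's conservative particle system and energy
non-conserving solutions to the Boltzmann equation: a counterexample to the predicted rate function},
Ann. Appl. Probab. 33 (2023); arXiv:2103.14550.

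\bibitem{KL} C.~Kipnis, C.~Landim, \emph{Scaling limits of interacting particle systems},
Springer, 1999.

\bibitem{KOV} C.~Kipnis, S.~Olla, S.~R.~S.~Varadhan,
\emph{Hydrodynamics and large deviation for simple exclusion processes},
Comm. Pure Appl. Math. 42 (1989).

\bibitem{KV} M.~Kotowski, B.~Vir\'ag, \emph{Large deviations for the interchange process on the
interval and incompressible flows}, Geom. Funct. Anal. 32 (2022).

\bibitem{LP} D.~A.~Levin, Y.~Peres, \emph{Mixing of the exclusion process with small bias},
J. Stat. Phys. 165 (2016).

\bibitem{QRV} J.~Quastel, F.~Rezakhanlou, S.~R.~S.~Varadhan, \emph{Large deviations for the symmetric
simple exclusion process in dimensions $d\ge3$}, Probab. Theory Related Fields 113 (1999).

\bibitem{RVV} M.~Rahman, B.~Vir\'ag, M.~Vizer, \emph{Geometry of permutation limits},
Combinatorica 39 (2019).

\bibitem{St} R.~P.~Stanley, \emph{On the number of reduced decompositions of elements of Coxeter
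groups}, European J. Combin. 5 (1984).

\bibitem{Wi} D.~B.~Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains},
Ann. Appl. Probab. 14 (2004).

\bibitem{Ya} H.-T.~Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models},
Lett. Math. Phys. 22 (1991).

\end{thebibliography}

\end{document}
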